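\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newcommand\bR{\mathbb{R}}
\newcommand\bS{\mathbb{S}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cH{\mathcal{H}}
\newcommand\cK{\mathcal{K}}
\newcommand\cM{\mathcal{M}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Optimal rate of convergence]
{The optimal rate of convergence of finite-difference approximations for elliptic Isaacs equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Fully nonlinear elliptic equations, Isaacs equations, finite differences, optimal error estimates}
\subjclass[2020]{35J60, 39A14, 65N15}

\begin{abstract}
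Monotone finite-difference approximations of uniformly elliptic Isaacs equations can converge almost as slowly as $h^{1/3}$. This happens with constant coefficients and smooth data, however the weights are chosen on a prescribed stencil. Conversely, for Lipschitz data the error is always $O(h^{1/3})$. Thus $1/3$ is the largest exponent that is valid in all dimensions and for all constants of ellipticity.
\end{abstract}

\maketitle

\section{Introduction}

Krylov \cite{Kr14} proved that the solutions $v_h$ of monotone finite-difference schemes for the uniformly elliptic Isaacs equation
\begin{equation}\label{isaacs}
H[v]:=\sup_{\alpha\in A}\inf_{\beta\in B}
\big[a^{\alpha\beta}_{ij}D_{ij}v+b^{\alpha\beta}_iD_iv-c^{\alpha\beta}v+f^{\alpha\beta}\big]=0
\end{equation}
satisfy $|v_h-v|\le Nh^\nu$ for some $\nu>0$. This extended results of Caffarelli and Souganidis \cite{CS} and Turanova \cite{Tu}. He pointed out that in all three papers $\nu$ is not explicit and may depend on the constant of ellipticity, whereas for convex equations there are concrete exponents that do not.

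Our goal is to find the best exponent of the latter kind for \eqref{isaacs}. It turns out to be $1/3$. For each $\nu>1/3$ and each sufficiently large stencil we construct an equation with constant coefficients and smooth data for which \emph{every} scheme built from pure second differences on that stencil has an error of at least $h^\nu$. These schemes are consistent of order two. We also prove that, under the assumptions of \cite{Kr14}, the error is $O(h^{\gamma/(2+\gamma)})$, where $\gamma$ is the H\"older exponent of $c$ and $f$. For $\gamma=1$ this is $O(h^{1/3})$.

Convergence without a rate is due to Barles and Souganidis \cite{BS} and Kuo and Trudinger \cite{KT}. The study of rates for Bellman equations began with \cite{Kr97}; see \cite{BJ} for its history. For suitable schemes and data the order is $1/2$ for degenerate Bellman equations \cite{DK} and at least $2/3$ for uniformly elliptic ones \cite{Kr12}. Our example shows that neither order survives the loss of convexity. For Isaacs equations, explicit rates were known in special cases such as obstacle problems \cite{Ja}. The assumptions of \cite{Kr14} were relaxed in \cite{Kr14b}, and finite elements were treated in \cite{SZ}, again with unspecified exponents. The lack of an explicit rate is noted in the survey \cite{NSZ}.

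The following heuristic, which is not used in the proofs, explains the number $1/3$. Along an optimal trajectory $x_t$ of the game, $(x_t,Dv(x_t))$ is a martingale in $\bR^{2d}$. Suppose that it pays $V$ visits to balls of radius $h$ in which $Dv$ deviates from affine functions by $A$ in all directions. The accumulated error is then $VAh$. The quadratic variation of $Dv(x_t)$ gives $VA^2\lesssim1$, and Aleksandrov's estimate in $\bR^{2d}$ gives $VhA^{1/2}\lesssim1$. Hence $VAh\lesssim h^{1/3}$. Our example nearly saturates both inequalities.

Several ideas are borrowed. Constructing a function first and then reading the operator off its set of Hessians is the method of Nadirashvili and Vl\u adu\c t \cite{NV}. Localized perturbations of a harmonic cubic appear in Chu \cite{Ch}. The use of Monge--Amp\`ere equations to produce barriers goes back to Aleksandrov and Krylov (see \cite{KrB}). Lin's estimate \cite{Li} was applied to the derivatives of solutions in \cite{CS} and \cite{ASS}. The weighted sum of partial determinants in Lemma \ref{step} is modeled on the height functions of \cite{EMM}.

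We end with some notation. By $\bS_\delta$ we denote the set of symmetric $d\times d$ matrices with eigenvalues in $[\delta,\delta^{-1}]$, and by $\cM^+(M)$ and $\cM^-(M)$ the maximum and the minimum of $\tr aM$ over $a\in\bS_\delta$. We write $M[l]=\langle Ml,l\rangle$, $D_l=\langle l,D\rangle$, and
$$
\delta_{h,l}u(x)=\frac{u(x+hl)-u(x)}h,\qquad
\Delta_{h,l}u(x)=\frac{u(x+hl)-2u(x)+u(x-hl)}{h^2}.
$$
The open ball with center $x$ and radius $R$ is $B_R(x)$, and $B_R=B_R(0)$.

\section{Main results}

Let $G\subset\bR^d$ be a bounded domain of class $C^2$, and let $A,B$ be separable metric spaces. The data in \eqref{isaacs} are functions on $\bR^d$. For each $x$ they are continuous in $\beta$, and continuous in $\alpha$ uniformly in $\beta$.

\begin{assumption}\label{ass}
There are $\delta,\gamma\in(0,1]$ such that for all $\alpha,\beta$

(i) $a^{\alpha\beta}\in\bS_\delta$, $c^{\alpha\beta}\ge0$, and $|b^{\alpha\beta}|,c^{\alpha\beta},|f^{\alpha\beta}|\le\delta^{-1}$;

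(ii) $a^{\alpha\beta},b^{\alpha\beta}$ are Lipschitz continuous and $c^{\alpha\beta},f^{\alpha\beta}$ are $\gamma$-H\"older continuous, with constant $\delta^{-1}$.
\end{assumption}

Then \eqref{isaacs} has a unique viscosity solution $v\in C(\bar G)$ vanishing on $\partial G$ (see \cite{Kr14,Kr14b}). As in \cite{Kr14}, a \emph{scheme} with a finite stencil $\Lambda\subset\bZ^d\setminus\{0\}$ is given by a representation
$$
a^{\alpha\beta}=\sum_{l\in\Lambda}a^{\alpha\beta}_l\,l\otimes l,\qquad
b^{\alpha\beta}=\sum_{l\in\Lambda}\bar b^{\alpha\beta}_l\,l,
$$
where $a^{\alpha\beta}_l\ge\delta_1$ and $|\bar b^{\alpha\beta}_l|\le\delta_1^{-1}$ for some $\delta_1>0$. Set
$$
H_h[u]=\sup_{\alpha}\inf_\beta\Big[\sum_{l\in\Lambda}\big(a_l^{\alpha\beta}\Delta_{h,l}u+\bar b_l^{\alpha\beta}\delta_{h,l}u\big)-c^{\alpha\beta}u+f^{\alpha\beta}\Big].
$$
Let $G_h=G\cap h\bZ^d$, let $G_h^o$ consist of the points of $G_h$ whose distance to $\partial G$ exceeds $h\max_\Lambda|l|$, and let $\partial_hG=G_h\setminus G^o_h$. For small $h$ the operator $H_h$ obeys the comparison principle, and there is a unique $v_h$ with $H_h[v_h]=0$ on $G_h^o$ and $v_h=0$ on $\partial_hG$ (see \cite{KT}). Put $\Lambda_s=\{l\in\bZ^d:0<|l|\le s\}$.

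\begin{theorem}\label{lower}
For every $\nu>1/3$ there exist $d$, $s_0$, and a smooth bounded convex domain $G\subset\bR^d$ with the following property. For each $s\ge s_0$ there is an equation \eqref{isaacs}, satisfying Assumption \ref{ass} with $\gamma=1$, such that

(i) the $a^{\alpha\beta}$ are constant, $b^{\alpha\beta}=0$, $c^{\alpha\beta}=0$, and the $f^{\alpha\beta}$ are affine in $G$;

(ii) the equation admits schemes with $\Lambda\subset\Lambda_s$ and $\bar b_l^{\alpha\beta}=0$;

(iii) for every such scheme and all sufficiently small $h>0$
$$
\max_{G_h}\,(v_h-v)\ge h^\nu .
$$
\end{theorem}

\begin{theorem}\label{upper}
Under Assumption \ref{ass} there is $\nu=\nu(d,\delta,\gamma)>\gamma/(2+\gamma)$ such that, for every scheme and all sufficiently small $h>0$,
$$
\max_{G_h}|v_h-v|\le Nh^\nu ,
$$
where $N$ depends only on $d,\delta,\gamma,\delta_1,\Lambda$, and $G$.
\end{theorem}

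The dimension in our example grows as $\nu\downarrow1/3$. We do not determine the best exponent in a fixed dimension, and we do not claim that Theorem \ref{upper} is sharp for $\gamma<1$.

Theorem \ref{lower} is proved in Section \ref{s4} on the basis of Section \ref{s3}. Theorem \ref{upper} is proved in Section \ref{s6} on the basis of Section \ref{s5}. The two proofs are independent, and each has its own notation.

\section{One step of the construction}\label{s3}

The example is obtained by modifying a cubic polynomial again and again on smaller scales. Each modification varies slowly in certain blocks of coordinates, and the second derivatives in these blocks keep the equation elliptic. The blocks take this role in turn.

Fix an integer $n\ge40$ and call the residues modulo $n$ \emph{classes}. To each set $b$ of one or two classes attach $k_0$ coordinates, the \emph{block} $b$, divided into four equal quarters. This makes $d_1=k_0n(n+1)/2$ coordinates. The remaining ones are
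$$
X=(x_1,\dots,x_m,\,y_0,\dots,y_{k_0+1},\,\sigma,\,t),\qquad m=200nd_1 .
$$
The total dimension $d$ grows linearly with $k_0$. Hence we can fix $k_0$ so large that each quarter contains $n(d+1)$ distinct pairs of coordinates. We index these pairs by $(j,a)$, where $j$ is a class and $a\in\{0,\dots,d\}$.

In this section and the next, $N$ denotes constants depending only on $n$ and $d$, and $Q$ is a prime that is large in comparison with all of them. Put
$$
\mu=Q^{-n},\quad r=Q^{-3}\mu^3,\quad \rho=Q^{-3}r,\quad \kappa=Q^5\mu^4,\quad U=Q^{-20}\mu^2r,
$$
and $\eta=U/r^2=Q^{n-17}$. For each class $i$ and coordinate $a$ choose a length $L_{i,a}$. It equals $1$ on $X$ and has a common value $L_{i,b}$ on each block $b$, and
\begin{equation}\label{lengths}
rL_{i+1,b}=L_{i,b}/Q\ \text{ if } i\in b,\qquad
Q^{-7}L_{i,b}\le L_{i+1,b}\le L_{i,b}\ \text{ if } i\notin b .
\end{equation}
This is possible since $2(3n+2)\le7(n-2)$. We normalize so that $L_{i,\{i\}}=1$, and $\min_iL_{i,b}=\mu^{-3}$ if $b$ has two elements. All lengths then lie in $[1,\mu^{-10}]$. Set
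$$
R_i(\lambda)=\{x:|x_a|\le\lambda L_{i,a}\ \forall a\},\qquad
J_i\psi=(\psi,L_{i,1}D_1\psi,\dots,L_{i,d}D_d\psi).
$$

Let $\theta_{i,b}=1$ if $i\in b$ and $\theta_{i,b}=\mu^3$ otherwise. With $x_0=L_{i,0}=1$ define
$$
P_i(x)=\sum\theta_{i,b}\,\frac{x_a}{L_{i,a}}\,\frac{x_cx_{c'}}{L_{i,b}^2}.
$$
The sum is over all blocks $b$, all $a\in\{0,\dots,d\}$, and all quarters of $b$ not containing $a$. In it, $\{c,c'\}$ is the pair with index $(i,a)$ in that quarter. We have $D^2P_i(x)=E_i(1,x)$, where $E_i$ is linear on $\bR^{1+d}$. If $\{c,c'\}$ has index $(j,a)$ in a quarter of $b$ not containing $a$, then for any vectors $A_i\in\bR^{1+d}$
\begin{equation}\label{read}
\sum_iE_i(A_i)[e_c\pm e_{c'}]=\pm2\theta_{j,b}L_{j,b}^{-2}A_{j,a}/L_{j,a}.
\end{equation}
Call a vector $l$ \emph{flat} if it lies in the $X$-space or on a coordinate axis. Then $E_i(A)[l]=0$ for all $A$. Let $\tilde P_i$ be $P_i$ with its quadratic part multiplied by $1-\eta^{-n}$ and its cubic part by $1-\eta^{-n}r^n$.

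Now fix a class $i$. Denote the blocks $\{i-1\},\{i\},\{i+1\}$ by $z^-,z,z^+$. Write $x=(\bar x,z)$ and $\bar x=(X,\zeta)$. Let $|\cdot|_*$ be the Euclidean norm after $z^-$ is multiplied by $Qr=1/L_{i,\{i-1\}}$.

A \emph{piece} is a pair $(S,\phi)$. Here $S$ is a subset of the $\bar x$-space, either a box with edges parallel to the axes or a segment parallel to a rational vector of the $X$-space. The \emph{height} $\phi$ is a smooth function on $\bR^d$. The \emph{beams} are the pieces
\begin{gather*}
S=\{0\le y_0\le0.9,\ |\bar x_a-\bar x^1_a|\le\rho\text{ for all other }a\},\\
\phi=9-11y_0+|\bar x-\bar x^1|^2-Q^7|z|^2,
\end{gather*}
where $\bar x^1$ runs over the points of $\rho\bZ^{k_0}$ in the $z^-$-space with $Qr|\bar x^1|_\infty\le2Q^{-2}$. On a beam, the height is negative for $y_0=0.9$ and exceeds $1.3$ for $y_0=3/4$, $z=0$.

\begin{lemma}\label{stage}
There exist $\psi,\varphi\in C_0^\infty(R_i(1/2))$, a finite set of points $p$, called centers, and a finite family of pieces containing the beams, such that the following holds.

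(i) We have $|\psi|\le1$ and $|D^2_z\varphi|\le Q^{-2}$. If $i\in b$, then $L_{i,b}^2|D_l^2J_i\psi|\le|l|^2/Q$ for $l$ in the block $b$.

(ii) The centers have $z=0$ and $|\bar p|_*\le N/Q$. The boxes $p+rR_{i+1}(3)$ are disjoint and lie in $R_i(N/Q)$. For $x'=(x-p)/r\in R_{i+1}(2)$ the function $\psi-U\tilde P_{i+1}(x')$ is affine, and for some vector $g_p$
$$
\varphi=\kappa\big(\langle g_p,D\tilde P_{i+1}(x')\rangle+Q^{-1}|z^+(x')|^2\big).
$$

(iii) For each center the cube $\{|\bar x-\bar p|_\infty\le r\}$, called its cage, is a piece. Its height $\phi_p$ is a quadratic polynomial with $D^2\phi_p\ge-NQ^2\mu^{-2}$. No other piece meets $p+rR_{i+1}(0.7)$. All pieces except the beams lie in $\{|\bar x|_*\le N/Q\}$.

(iv) Let $(S,\phi)$ be a piece, $\bar x\in S$, and $|z|_\infty\le1/Q$. Then $|D_z^2\phi|\le3Q^7$. If $|z|_\infty\ge Q^{-3}$, then $\phi<0$. If $|z|_\infty\le Q^{-3}$ and $l$ is parallel to an edge of $S$, then
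$$
D_l^2(\varphi+\phi)\ge|l|^2+Q^8|D_l^2J_i\psi|.
$$

(v) Let $\bar x$ be a vertex of $S$ and $|z|_\infty\le Q^{-3}$. Then either $\phi(x)<0$; or $\bar x\in S'$ and $\phi(x)<\phi'(x)$ for another piece $(S',\phi')$; or $\bar x=\bar p+\frac34re_{y_0}$ and $\phi(x)<\phi_p(x)+1.1\kappa$ for a center $p$.
\end{lemma}

Proof. Write $L'_a=L_{i+1,a}$. A \emph{word} is an element of $\{1,\dots,Q\}^m$, regarded as a vector in the first $m$ coordinates. The words used below are chosen in Step 3.

\emph{Step 1. Centers.} A \emph{label} is a pair $(\zeta^0,\ell)$, where $\zeta^0$ has coordinates in $\rho\bZ$, $|\zeta^0|_*\le1$, and $\ell$ is an affine function of $\bar x$. We require that $D_a\ell\in\mu^2\bZ$ for the coordinates of $X$, that $L'_aD_a\ell\in\mu^9\bZ$ for those of $\zeta$, that $\ell(0,\zeta^0)\in\mu^9\bZ$, and that all these numbers be at most $1/10$ in absolute value. Each label has a word $\omega$. Put
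$$
\Phi_\ell(x)=10-Q^2\Big(|\bar x|_*^2+\sum_a(L'_aD_a\ell)^2+\mu^{-2}(t+\ell(\bar x))^2\Big)-Q^7|z|^2 .
$$

On the plane $\zeta=\zeta^0$ we may use $t'=t+\ell$ as a coordinate in place of $t$. Let $y^*=10.75re_{y_0}+10re_{y_1}$. The \emph{hubs} of the label are the points of this plane at which $t'\in\mu^3\bZ$ and
$$
x_a\equiv\mu D_a\ell+Qr\omega_a\ \ (a\le m),\qquad y\equiv y^*,\qquad\sigma\equiv t'\pmod\mu .
$$
They form an affine lattice. In the new coordinates it has the basis consisting of the long vectors $\mu e_{y_j}$, $\mu e_a$ $(a\le m)$, $\mu(e_\sigma+e_{y_1}+e_{y_2})$ and the short vector $\mu^3(e_\sigma+e_{t'})$. We order it so that $\mu e_{y_0}$ comes first. These vectors are rational in the original coordinates.

For each hub $\bar o$ with $\Phi_\ell(\bar o,0)\ge-1$ declare $p=(\bar o-y^*,0)$ a center with this label, and put
$$
f_p(x)=\ell(\bar x)+\mu^2r\tilde P_{i+1}((x-p)/r).
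$$
At such a hub $|\bar o|_*$, $L'_a|D_a\ell|$, and $|t'|/\mu$ are at most $4/Q$.

\emph{Step 2. Segments.} There are four kinds.

The \emph{entrance} of $p$ has its midpoint at the hub and one end, the \emph{tip}, at $\bar p+\frac34re_{y_0}$. It carries the label of $p$.

For each vertex $\bar v$ of the cage and each $z^0\in\mu^2\bZ^{k_0}$ with $|z^0|_\infty\le Q^{-3}$ there is a \emph{fork}. It has its own word $\omega'$, and its ends are $\bar q=\bar v\pm rQ^{-2}\omega'$.

Through each such end there passes an \emph{exit} $\{\bar q+10r\tau e:|\tau|\le1\}$. To define $e$, split $P_{i+1}$ into the terms with $b=\{i+1\}$ and the rest. At $(\bar q-\bar p)/r$ the coordinates $z^+$ equal $\pm1$. Take a rational $e$ in the span of $e_{y_1},\dots,e_{y_{k_0+1}}$, with $|e|_\infty=1$, along which the $z^+$-gradient of the first part is constant. This imposes $k_0$ linear conditions on $k_0+1$ unknowns. The whole gradient of the first part is then constant on the exit, and its $X$-components are integers.

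In the variables $\hat x_a=(x_a-p_a)/(rL'_a)$, the second part, the difference $P_{i+1}-\tilde P_{i+1}$, and their gradients are $O(\mu^3)$ on the exit. Indeed, for $b\ne\{i+1\}$ either $\theta_{i+1,b}=\mu^3$ or $L_{i+1,b}\ge\mu^{-3}$. By rounding the tangent function of $f_p(\cdot,z^0)$ at $\bar q$ we therefore get a label $(\zeta(\bar q),\ell_q)$ with the following property. The function $Y=(f_p-\ell_q)/(\mu^2r)$ is a polynomial in $\hat x$ with coefficients bounded by $N$, and on the exit, for $|z|_\infty\le1/Q$,
\begin{equation}\label{exit}
|Y|+\sum_{a\notin z}|\partial Y/\partial\hat x_a|\le N(\mu^3+Q|z-z^0|).
\end{equation}
The exit carries this label. Note that $|D_a\ell_q-D_a\ell|\le4\mu^2$ for $a\le m$.

A \emph{root} is an end of an exit, the end of an entrance other than its tip, or a vertex $(X,\zeta)$ of a beam with $y_0=0$. The last kind has the label $(\zeta,0)$. Each root is within $N\mu^3$ of a hub of its label. Starting from a root, we round the lattice coordinates one after another. If the $j$th coordinate of a current point is not an integer, we draw through this point the segment parallel to the $j$th basis vector between the two adjacent integer values, and continue from both ends. This segment is a \emph{branch} of order $j$ and carries the label of the root. The process ends at hubs, and all current points stay within $N\mu^3$ of hubs.

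\emph{Step 3. Separation.} Let $S_\ell$ be the union of the entrances, exits, and branches whose labels contain the function $\ell$. We include the beams in $S_0$. We claim that, for a suitable choice of words,

(a) the $X$-projections of different sets $S_\ell$ are at least $rQ^{-2}/2$ apart;

(b) the $X$-projections of different centers are at least $Qr$ apart;

(c) no beam or branch meets a box $p+rR_{i+1}(4)$.

Call two labels neighbors if their numbers $D_a\ell$ differ by at most $8\mu^2$ for all but two indices $a\le m$. Call two forks neighbors if the labels of their centers are neighbors and the $X$-projections of the centers are within $N\mu$ of each other. Counting the remaining parameters, we see that a label or a fork has at most $\mu^{-30d_1}$ neighbors. The values at $1,\dots,m$ of the polynomials of degree less than $m/5$ modulo $Q$ give $\mu^{-40d_1}$ words, any two of which agree in fewer than $m/5$ places (the Reed--Solomon code). Assign these words greedily, first to labels and then to forks, so that distinct neighbors get distinct words.

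Define the \emph{mark} of a hub or an exit as the list of its first $m$ coordinates modulo $\mu$, and give the beams the mark $0$. The entries of a mark have one of the forms
$$
0,\qquad\mu D_a\ell+Qr\omega_a,\qquad\mu D_a\ell+Qr\omega_a\pm r\pm rQ^{-2}\omega'_a ,
$$
where for an exit $\ell$ and $\omega$ belong to its center. Two entries are at least $rQ^{-2}$ apart unless they have the same form and the same ingredients. This gives (b) for centers with different labels. For equal labels (b) holds since hubs are at least $\mu^3/N$ apart.

On a segment or beam in $S_\ell$, each of the first $m$ coordinates, with at most one exception, agrees within $\rho$ with the entry of one of two marks: that of the root and that of the hubs. Suppose that two such sets come closer than $rQ^{-2}/2$ in $X$. Then the labels and forks involved are neighbors, and two of the marks agree in at least $(m-2)/4\ge m/5$ places. Hence both marks belong to hubs of the same label, to the same exit, or to beams. In each case the two functions $\ell$ coincide, and (a) follows.

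For (c), note that all centers have $y\equiv0$, while $y_0\equiv10.75r$ on branches of order greater than one. On a branch of order one issuing from an entrance or an exit, some $y_j$ with $j\ge1$ stays at least $9r$ away from $\mu\bZ$. The beams and their branches of order one have the mark $0$, which is far from the marks of the centers.

\emph{Step 4. The functions.} In the torus $\bR^3/\bZ^3$ consider the three strips
$$
\{(\lambda,0,0)+\tau e:|\lambda|\le1/4,\ \tau\in\bR\},\qquad e=(1,1,1),\ (0,1,0),\ (0,0,1).
$$
They meet only along their common segment $\tau=0$, and transversally. So $\lambda$ is a Lipschitz function on their union, and it extends to a periodic Lipschitz function $\Gamma$. On a line through a hub with $|t'|\le\mu/4$ in the direction of a long vector, $t'$ is constant and $\mu\Gamma((\sigma,y_1,y_2)/\mu)=t'+O(r)$.

Mollify $\mu\Gamma((\sigma,y_1,y_2)/\mu)-t$ on the scale $\rho$, and multiply it by a standard cutoff supported in $R_i(1/2)$ and equal to one on $R_i(1/4)$. Call the result $g$. Then $|g-\ell|\le N\mu^3$ on $S_\ell$.

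Let $\chi_\ell$ equal one within distance $1$ of $S_\ell\times\{0\}$ and vanish beyond distance $2$. Here we use the maximum norm with the unit $\rho$ for $X$ and the units $rL'_a$ for the other coordinates, and the derivatives of $\chi_\ell$ are bounded in these units. By (a) the supports are disjoint, and $|g-\ell|\le N\mu^3$ on them. Let $\chi_p$ be a standard cutoff supported in $p+rR_{i+1}(3)$ and equal to one on $p+rR_{i+1}(2)$. Define
$$
\psi^1=g+\sum_\ell\chi_\ell(\ell-g),\qquad
\psi=Q^{-20}\Big(\psi^1+\sum_p\chi_p(f_p-\psi^1)\Big),
$$
$$
\varphi=\sum_p\chi_p\Big(\frac{\kappa}{Qr^2}|z^+(x-p)|^2-2Q^2\sum_a(L'_a)^2D_a\ell\,D_a(f_p-\ell)\Big),
$$
where $\ell$ in the last sum belongs to $p$. Assertion (ii) is clear.

The factors multiplying the cutoffs in $\psi^1$ and $Q^{20}\psi$ are $O(\mu^3)$. By \eqref{lengths}, applying $L_{i,a}D_a$ to these products costs a factor of at most $NQ^7/r$, and at most $NQ$ if $a$ lies in a block containing $i$. Hence $L_{i,b}^2|D_l^2J_i\psi|\le NQ^{-8}|l|^2$ for $l$ in such a block. Likewise $|\varphi|\le NQ\mu^2$ and $|D^2_z\varphi|\le NQ^3\mu^2$. This proves (i).

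On each segment let $\tau\in[-1,1]$ be the linear parameter, extended to an affine function of $X$, with $\tau=-1$ at tips. Let $|z|_\infty\le Q^{-3}$. The function $\psi$ is affine near beams and branches, and $J_i\psi$ is affine in flat directions near cages and forks. On an exit $Q^{20}\psi=\ell_q+\chi_p(f_p-\ell_q)$, so \eqref{exit} gives
\begin{equation}\label{drift}
|\partial_\tau^2J_i\psi|\le NQ^{-12}(\mu^4+|z-z^0|^2).
\end{equation}
On an entrance only the terms with $b=\{i\}$, of weight $\mu^3$, contribute to $f_p-\ell$ and its gradient. Therefore $|\partial^2_\tau J_i\psi|\le Q^{-12}\mu^4$ there.

\emph{Step 5. Heights.} Put $\kappa_1=Q^3\mu^4$. Let $\ell$ belong to the label of the segment or, for cages and forks, of the center. We prescribe $\varphi+\phi$ as follows:
$$
\begin{array}{ll}
\text{cage:}&\Phi_\ell+\varphi-\kappa+\kappa Q^{-1}r^{-2}|\bar x-\bar p|^2,\\[2pt]
\text{fork:}&\Phi_\ell+\varphi-\kappa/2-2|z-z^0|^2+\mu^4\tau^2,\\[2pt]
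\text{exit:}&\Phi_\ell-(d+1)\kappa_1-(1-\tau^2)(\mu^4+|z-z^0|^2),\\[2pt]
\text{branch of order }j\text{:}&\Phi_\ell-(d+1-j)\kappa_1-N_1Q^2\mu_j(1-\tau^2),\\[2pt]
\text{entrance:}&\Phi_\ell+\kappa_1(\tau^2-(d+2)\tau).
\end{array}
$$
Here $\mu_j=\mu^2$ for long branches and $\mu_j=\mu^4$ for short ones. Assertion (iii) follows from the construction and from (b) and (c).

We have $|\partial_\tau^2\Phi_\ell|\le NQ^2\mu_j$ on branches, because $t'$ is constant on the long ones. On the other segments $|\partial_\tau^2\Phi_\ell|\le NQ^2\mu^{-2}r^2=NQ^{-4}\mu^4$. Together with \eqref{drift} and the remarks around it, this gives (iv) for a suitable $N_1=N_1(n,d)$.

It remains to check (v). At a vertex of a cage, a fork with $|z-z^0|_\infty\le\mu^2$ is higher. At an end $\bar q$ of a fork, expanding the squares in $\Phi_{\ell_q}$ and using $|t+\ell|\le\mu$, we find
$$
|\Phi_{\ell_q}-\Phi_\ell-\varphi|\le N\kappa/Q+NQ^2\mu^2|z-z^0|\le N\kappa/Q+|z-z^0|^2,
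$$
so the exit is higher.

At the point through which a branch was drawn we have $\mu_j(1-\tau^2)\le N\mu^4$, since this point is within $N\mu^3$ of a hub. Hence the branch is higher there than the exit, entrance, beam, or branch of lower order that ends at this point. If a branch ends at a hub, then either the entrance through this hub is higher, or the hub has no center and the height is negative. At the remaining vertices of a beam the height is negative. Finally, at a tip $\phi-\phi_p\le\kappa+N\kappa/Q$. The lemma is proved.

\section{Proof of Theorem \ref{lower}}\label{s4}

Choose $n$ so that $(n+28)/(3n+3)<\nu$, fix $Q$, and apply Lemma \ref{stage} to every class. Let $s_0\ge2$ be such that each segment is parallel to a vector of $\Lambda_{s_0}$, and let $s\ge s_0$. Take a smooth convex domain $G$ with $R_0(5/4)\subset G\subset R_0(3/2)$. Three more constants will be chosen in this order: a large $K$, a small $\varrho$, and a small $h_*$. By $C$ we denote constants that may depend on all these parameters but not on $h$.

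We first add the term that the scheme gets wrong. For the class $i$ write $\varphi_i=\varphi$ and
$$
\psi_i=\psi+\varrho^3\chi\cos\vartheta,\qquad\vartheta=\langle\varpi,x\rangle/\varrho,\qquad\varpi=2se_1+e_2 .
$$
Here $\chi$ is a cutoff supported in $R_i(1/2)\cap\{y_0>1/4\}$. It equals one near the points over the beams with $0.3\le y_0\le0.4$ and $|z|_\infty\le1/Q$. For small $\varrho$, the function $\psi_i$ satisfies Lemma \ref{stage} (ii), and also (i) with doubled bounds. Its third derivatives are bounded independently of $\varrho$.

\subsection*{Cells}
Let $\varepsilon_0\ge0$ and $\varepsilon_k=\varepsilon_0(\kappa/U)^k$. A \emph{cell} of level $k$ has class $k$ modulo $n$ and local coordinates $\xi_k(x)=r^{-k}x+\text{const}$. There is one cell of level $0$, with $\xi_0(x)=x$. We give it fictitious ancestors by putting $\xi_{k-1}=p+r\xi_k$ for $k\le0$, with any center $p$ of class $k-1$.

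A cell of level $k\ge0$ has one child for each center $p$ of its class. If $\xi_k(x_p)=p$, the child has the coordinates
\begin{equation}\label{child}
\xi_{k+1}=(\xi_k-p)/r+\eta^{-n}\xi_{k+1-n}(x_p)+\varepsilon_{k+1}(1-\eta^{-n}r^n)g_p .
\end{equation}
We only use levels at which $\varepsilon_{k+1}$ is so small that the last two terms together are at most $\mu^5\ll\rho$. The \emph{core} and the \emph{plateau} of the child are the sets where $\xi_k\in p+rR_{k+1}(2/3)$ and $\xi_k\in p+rR_{k+1}(2)$, respectively.

Let $I_j$ be the projection onto the block $\{j\}$. Define
\begin{gather*}
u^0=\sum_{j=1-n}^0U^jP_j(\xi_j),\qquad w^0=u^0+\varepsilon_0Q^{-1}|I_0x|^2,\\
w^{k+1}=w^k+U^k\sum(\psi_k+\varepsilon_k\varphi_k)(\xi_k),
\end{gather*}
where the last sum is over the cells of level $k$. By Lemma \ref{stage} (ii), \eqref{child}, and induction, on the plateau of a cell of level $k$
\begin{equation}\label{hess}
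D^2w^k=\sum_{j=k+1-n}^k\eta^jE_j(1,\xi_j)+\frac2Q\sum_{j=0}^k\varepsilon_j\eta^jI_j ,
\end{equation}
where the $\xi_j$ belong to the cell and its ancestors. The factors in $\tilde P_i$ and the shift in \eqref{child} were chosen so that the term of level $k+1-n$ is absorbed in that of level $k+1$.

We say that a cell of level $k\ge0$ \emph{serves} $x$ if $\xi_k(x)\in R_k(3/2)$ and $x$ is not in the core of any of its children. In that case put
$$
M_0=\sum_{j=k+1-n}^k\eta^{j-k}E_j(1,\xi_j(x))+(D^2\psi_k)(\xi_k(x)).
$$
These matrices are uniformly bounded. Let $\cH$ be the set of those obtained with $\varepsilon_0=0$, and let $u=\lim w^k$ for $\varepsilon_0=0$.

\begin{lemma}\label{super}
If $F$ is uniformly elliptic and positively homogeneous, and $F\le0$ on $\cH$, then $F(D^2u)\le0$ in $G$ in the viscosity sense.
\end{lemma}

Proof. If $x$ lies in finitely many cores, then $u$ is smooth near $x$ and $D^2u(x)\in\eta^k\cH$ for some $k$. Otherwise $x$ lies in a core of each level $k\ge1$. By \eqref{read} with $a=0$ and Lemma \ref{stage} (i), there is $l=e_c-e_{c'}$ in the block $\{k\}$ such that $D_l^2w^{k+1}\le-\eta^k$ on the plateau. Since $|u-w^{k+1}|\le4U^{k+1}$, we get $\Delta_{r^k,l}u(x)\le-\eta^k/2\to-\infty$. So no smooth function touches $u$ from below at $x$. The lemma is proved.

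\begin{lemma}\label{compare}
Let $\varepsilon_0\ge0$, and let a cell of level $k$ and class $i$ serve $x$. Let $M'\in\cH$, and let $a_0$ be any coordinate. Denote by $\Lambda^b$ the set of vectors $e_c\pm e_{c'}$ with $c\ne c'$ in the block $b$ and $c,c'\ne a_0$. Then one of the following holds, with $C$ independent of $h_*$.

(a) For every $\lambda\ge0$ there is $\Delta\ge0$ such that $T=M_0-\lambda M'$ satisfies $\max_{\Lambda^{\{i\}}}T[l]\ge\Delta$, $|T|\le C\Delta$, and, for flat $l$,
$$
|T[l]|\le N|D_l^2J_i\psi_i(\xi_k(x))|\Delta+C|l|^2\Delta^2 .
$$

(b) For some block $b$ and all $\lambda\ge0$ we have $\max_{\Lambda^b}(M_0-\lambda M')[l]\ge(1+\lambda)/C$.
\end{lemma}

Proof. Index the $n$ terms by their classes, and let $i'$ be the class of the cell defining $M'$. Then
$$
M_0=\sum_jE_j(A_j)+D^2\psi_i(\xi_i),\qquad
\lambda M'=\sum_jE_j(A'_j)+\lambda D^2\psi_{i'}(\xi'_{i'}),
$$
where $A_j=\lambda_j(1,\xi_j)$, $A'_j=\lambda'_j(1,\xi'_j)$, $\lambda_i=1$, and $\lambda'_{i'}=\lambda$. Put $|A|_j=\max_a|A_a|/L_{j,a}$. Each index $(j,a)$ is used in at least three quarters of a block, so \eqref{read} is available within $\Lambda^b$.

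Suppose first that one of three cases occurs: $i'=i$; or $i'=i+1$ and $\xi'_{i'}\notin R_{i'}(1/2)$; or $i'=i-1$ and $\xi'_{i'}\in p+rR_i(2)$ for a center $p$. Then, after changing the vectors $A_j'$, we can write
$$
\lambda M'=\sum_jE_j(A'_j)+\lambda'D^2\psi_i(\xi'),\qquad A'_i=\lambda'(1,\xi'),\quad\lambda'\ge0 .
$$
In the second case this holds because $D^2\psi_i(\xi_i')$ is in the range of $E_{i+1}$. In the third case it follows from \eqref{hess} for the child, whose function $\psi_i$ vanishes outside its core. Let
$$
\Delta=\max_j\theta_{j,\{i\}}L_{j,\{i\}}^{-2}|A_j-A'_j|_j\ \ge\ |A_i-A_i'|_i .
$$
The differential of the function $\lambda'(1,\xi')\mapsto\lambda'D_l^2\psi_i(\xi')$ has norm at most $N|D_l^2J_i\psi_i(\xi')|$ with respect to $|\cdot|_i$. Now (a) follows from \eqref{read}, Lemma \ref{stage} (i), and Taylor's formula.

In all other cases put $b=\{i,i'\}$. For each $j\in b$, one of the points $\xi_j,\xi_j'$ lies in a box $p+rR_{j+1}(t_1)$ and the other lies outside $p+rR_{j+1}(t_2)$, where $(t_1,t_2)$ is $(0.6,2/3)$ or $(1.6,2)$. Hence $|\xi_j-\xi'_j|_j\ge Q^{-7}r/20$. For $l\in\Lambda^b$ we have $L^2_{j,b}|D_l^2\psi_j|\le NQ^2U$ at the inner point. By Lemma \ref{stage} (i), it follows that at both points
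$$
(\lambda_j+\lambda_j')L^2_{j,b}|D_l^2\psi_j|\le NQ^{-1}(\lambda_j+\lambda'_j)|\xi_j-\xi'_j|_j\le NQ^{-1}|A_j-A'_j|_j .
$$
By \eqref{read}, the maximum in (b) is therefore at least $\max_{j\in b}L_{j,b}^{-2}|A_j-A'_j|_j$, which is at least $(1+\lambda)/C$. The lemma is proved.

\subsection*{A discrete subsolution}
Given $h\le rh_*$, let $h_k=h/r^k$ and define $k_*$ by $rh_*<h_{k_*}\le h_*$. Choose $\varepsilon_0$ so that $\varepsilon_{k_*}=h_{k_*}^2\varrho^{-1/2}$. Since $U/\kappa=Q^{-n-28}$ and $r=Q^{-3n-3}$, we have
\begin{equation}\label{eps}
h_k^2\le\varrho^{1/2}\varepsilon_k\quad(k\le k_*),\qquad\varepsilon_0\ge C^{-1}h^{(n+28)/(3n+3)} .
\end{equation}

Let $\tilde w$ be $w^{k_*+1}$ with two changes. First, omit $\varphi_{k_*}$. Second, call the cores of level $k_*+1$ \emph{pits}, and on each pit replace the function by $U^{k_*}|\xi_{k_*}|^2$ plus an affine function. Choose the affine function so that, on the corresponding plateau, this polynomial lies below the original function by at most $C(Q)U^{k_*}$.

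A cell of level $k<k_*$ has the pieces of Lemma \ref{stage}. A cell of level $k_*$ has only the parts $y_0\ge0.3$ of the beams, with the heights
$$
\phi-\phi_0(y_0)+\tfrac1{12}\varrho^{3/2}\chi\,\phi_1(\vartheta).
$$
Here $\phi_0\ge0$ is smooth, vanishes for $y_0\ge0.4$, and equals $10$ at $0.3$. The function $\phi_1$ is smooth and periodic, and
\begin{equation}\label{corr}
\phi_1''(\vartheta)+s^2\max(4\cos\vartheta,\cos\vartheta)\ge1 .
\end{equation}
It exists because the mean of the second term is $3s^2/\pi>1$.

Put $q_{\cC}=0$ for the cell of level $0$. If $\cC'$ is the child, with center $p$, of a cell $\cC$ of level $k$, put $q_{\cC'}=q_{\cC}+\varepsilon_kU^k\phi_p(\xi_k)$. To a piece $(S,\phi)$ of $\cC$ assign the function
\begin{equation}\label{piecefn}
\tilde w+q_{\cC}+\varepsilon_kU^k\big(\phi(\xi_k)-K\dist^2(\bar\xi_k,S)\big),
\end{equation}
defined where $\dist(\bar\xi_k,S)\le\rho$ and $|z(\xi_k)|_\infty\le1/Q$. Let $w$ be the maximum of $\tilde w$ and all these functions.

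\begin{lemma}\label{sub}
One can choose $K,\varrho,h_*$, and $C$ so that the following holds. For each $x\in G$ there are $k$ and numbers $\pi_l$, $l\in\Lambda_s$, with $\Delta_{h,l}w(x)\ge\eta^k\pi_l$. Either all $\pi_l\ge0$, or for each $M'\in\cH$ there are a symmetric matrix $M$ and a subspace $V$ spanned by vectors of $\Lambda_s$ such that $\pi_l\ge M[l]$ on $\Lambda_s\cap V$ and, for all $\lambda\ge0$,
\begin{equation}\label{star}
C\max_{l\in\Lambda_s\cap V}(M-\lambda M')[l]\ge|M-\lambda M'|+\max_{l\in\Lambda_s}|\pi_l-M[l]| .
\end{equation}
\end{lemma}

Proof. Let $W$ be one of the competing functions with $W(x)=w(x)$.

We first choose $K$. Suppose that $W$ is given by \eqref{piecefn}, and let $\xi=\xi_k(x)$. The pieces of a cell lie inside its own cage, so $w(x)\ge(\tilde w+q_{\cC})(x)$. Hence $K\dist^2(\bar\xi,S)\le\phi(\xi)$. For large $K$ it follows that $\dist(\bar\xi,S)=O(K^{-1/2})$ and $|z(\xi)|_\infty<Q^{-3}$.

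The point of $S$ nearest to $\bar\xi$ cannot be within $1/K$ of a vertex. Indeed, by compactness the inequalities in Lemma \ref{stage} (v) hold with a fixed margin. The first of them contradicts $\phi(\xi)\ge0$; this also covers the level $k_*$. The second makes the function assigned to $S'$ larger than $W$, because
$$
K\dist^2(\bar\xi,S')\le K\dist^2(\bar\xi,S)+O(K^{-1/2}).
$$
In the third case $x$ lies over a beam of the child, where the height exceeds $1.2$. The function assigned to that beam is larger than $W$, since $\varepsilon_{k+1}U^{k+1}=\kappa\varepsilon_kU^k$.

Thus, for large $K$ and small $h_*$, the function $W$ is defined at all points $x\pm hl$, $l\in\Lambda_s$. Moreover, some $l_0\in\Lambda_s$ is parallel to an edge of $S$ and is such that $\dist(\cdot,S)$ is constant on the segment of length $1/(NK)$ centered at $\bar\xi$ in the direction $l_0$.

In each case below we specify a cell. We denote its level by $k$, and put $\varepsilon=\varepsilon_k$ and $\pi_l=\eta^{-k}\Delta_{h,l}W(x)$. Three observations will be used.
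\begin{itemize}
\item The numbers $\varepsilon_j\eta^j$ grow by the factor $Q^{11}\mu^{-2}$ per level. So, by Lemma \ref{stage} (iii), $D^2q_{\cC}\ge-NQ^{-9}\varepsilon\eta^k$ for cells $\cC$ of level at most $k$.
\item By \eqref{hess} and \eqref{eps}, $\pi_l=M_0[l]+O(\varepsilon)$ uniformly in $h_*$, provided that $x$ and $x\pm hl$ are not in a pit.
\item If $\langle\varpi,l\rangle=0$, or if $\chi$ vanishes near $\xi_k(x)$, then replacing differences of the smooth terms by derivatives changes $\pi_l$ by $O(\varrho^{1/2}\varepsilon)$, uniformly in $\varrho$.
\end{itemize}

\emph{Case 1: $W=\tilde w$, or $W$ is assigned to a cage and $x$ is in the core of the corresponding child.} Take the deepest cell of level $k\le k_*$ whose core contains $x$, or the cell of level $0$ if there is none. If $x$ is in a pit, then $\pi_l\ge2|l|^2-O(\varepsilon)\ge0$. Otherwise the cell serves $x$. If $x$ is next to a pit, let $a_0$ be a coordinate in which it lies outside this pit; if not, let $a_0$ be arbitrary. Differences with $l_{a_0}=0$ do not meet the pit. Let $V$ consist of the vectors of the block $\{k\}$ with $l_{a_0}=0$.

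The distance to the cage, if present, does not depend on the block $\{k\}$ near $x$. To see this, let the cage be a piece of level $j<k$. If $j\equiv k$, there is nothing to prove. Otherwise, up to the shifts in \eqref{child},
$$
\xi_{j+1}(x)=p_{j+1}+rp_{j+2}+\dots+r^{k-j-1}\xi_k(x),
$$
where the $p$'s are centers. Since $L_{k,\{k\}}=1$ and $|\bar p|_*\le N/Q$ for all centers, the coordinates of this point in the block $\{k\}$ are at most $0.8$ in absolute value. So they lie strictly inside the cage.

The term $I_k$ in \eqref{hess} and the bound on $D^2_z\varphi$ now show that $\pi_l\ge M[l]$ on $V$ for $M=M_0+\varepsilon Q^{-1}I_k$.

\emph{Case 2: $W$ is assigned to a beam of level $k_*$, and $y_0\le0.4$ at $\xi$.} Take the cell of this beam. Since $\chi=1$ near $\xi$, the truncation error of $\varrho^3\cos\vartheta$ and the term with $\phi_1$ together contribute
$$
\tfrac1{12}\varepsilon\varrho^{-1/2}\langle\varpi,l\rangle^2\big(\langle\varpi,l\rangle^2\cos\vartheta+\phi_1''(\vartheta)\big)+o(\varepsilon)
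$$
to $\pi_l$ as $h_*\to0$. Redefine $l_0$ as $e_1$ if $\cos\vartheta\ge0$, and as $e_2$ otherwise. Let $V$ be spanned by $l_0$ and the block $\{k\}$. For $l\in\Lambda_s\cap V$, the number $|\langle\varpi,l\rangle|$ is zero or at least $2s$ in the first case, and at most $s$ in the second. By \eqref{corr}, the contribution is at least $\frac1{12}\varepsilon\varrho^{-1/2}\langle\varpi,l\rangle^2+o(\varepsilon)$. The distance term contributes at least $-2K\varepsilon\langle l_0,l\rangle^2$. So for small $\varrho$ we have $\pi_l\ge M[l]$ on $V$ with $M=M_0+\varepsilon M_1$, where $M_1$ is bounded and
\begin{equation}\label{ridge}
\begin{gathered}
M_1[l]\ge-4Q^7|l|^2\ \text{ for $l$ in the block }\{k\},\\
M_1[l_0]\ge\tfrac12+Q^8|D_{l_0}^2J_k\psi_k(\xi)| .
\end{gathered}
\end{equation}

\emph{Case 3: all remaining possibilities.} The cell to which the piece belongs serves $x$. Take the vector $l_0$ found above, choosing $l_0=e_{y_0}$ on a beam if $0.2\le y_0\le0.6$. Let $V$ again be spanned by $l_0$ and the block $\{k\}$. The distance term has zero differences along $V$. By Lemma \ref{stage} (iv) and continuity, for large $K$ and small $\varrho$ we again have $\pi_l\ge(M_0+\varepsilon M_1)[l]$ on $V$, with a bounded $M_1$ satisfying \eqref{ridge}.

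In all three cases $|\pi_l-M[l]|\le C\varepsilon$ for all $l\in\Lambda_s$. Next to a pit this holds because $h_{k_*}$ and $\varepsilon_{k_*}$ are bounded below by constants.

Now take $M'\in\cH$ and suppose that Lemma \ref{compare} (a) holds. The right side of \eqref{star} is at most $C(\Delta+\varepsilon)$. In Case 1 the maximum on the left is at least $\Delta+\varepsilon/Q$. In Cases 2 and 3 it is at least $\Delta/2$ if $\Delta\ge16Q^7\varepsilon$. If $\Delta<16Q^7\varepsilon$, then $(M-\lambda M')[l_0]\ge\varepsilon/4$ for small $h_*$, by \eqref{ridge} and because $l_0$ is flat. So \eqref{star} holds.

If Lemma \ref{compare} (b) holds, take instead $V=\operatorname{span}\Lambda^b$ and $M=M_0-\varepsilon^{1/2}I$. Then \eqref{star} is clear for small $h_*$. The lemma is proved.

\subsection*{The equation}
For a small $\delta_0>0$ and $V$ as in Lemma \ref{sub} put
$$
\cA_V=\operatorname{conv}\{l\otimes l:l\in\Lambda_s\cap V\}+\delta_0\sum_{l\in\Lambda_s}l\otimes l .
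$$
For $\pi\in\bR^{\Lambda_s}$ let $\cA(\pi)$ be the set of $a\in\cA_{\bR^d}$ such that $\sum a_l\pi_l\ge0$ for \emph{every} representation $a=\sum_{\Lambda_s}a_l\,l\otimes l$ with $a_l\ge0$. Let $\Pi$ be the set of $\pi$ such that for each $M'\in\cH$ some $a\in\cA(\pi)$ satisfies $\tr aM'\le0$.

We claim that the second alternative in Lemma \ref{sub} implies $\pi\in\Pi$. Put $e=\max|\pi_l-M[l]|$. For small $\delta_0$, \eqref{star} gives
$$
\max_{a\in\cA_V}\tr a(M-\lambda M')\ge e/C\qquad\text{for all }\lambda\ge0 .
$$
By the minimax theorem, some $a\in\cA_V$ satisfies $\tr aM\ge e/C$ and $\tr aM'\le0$. Taking the trace over $V^\perp$ shows that any representation of $a$ has $\sum_{l\notin V}a_l\le C'\delta_0$, where $C'$ depends only on $s$ and $d$. Hence
$$
\sum a_l\pi_l\ge\tr aM-C'\delta_0e\ge0
$$
if $\delta_0$ is small, independently of $h$. This proves the claim.

Let $A=B=\mathbb N$. Take a dense sequence $\pi^\alpha$ in $\Pi$ and, for each $\alpha$, a dense sequence $a^{\alpha\beta}$ in $\cA(\pi^\alpha)$. Set $f^{\alpha\beta}=\tr a^{\alpha\beta}D^2u^0$ in $G$, and cut it off outside $G$. Since $u^0$ is a cubic polynomial, Assumption \ref{ass} and assertions (i) and (ii) of the theorem hold.

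The operator $F(M)=\sup_\alpha\inf_\beta\tr a^{\alpha\beta}M$ is nonpositive on $\cH$. We have $F(D^2(v+u^0))=0$ in $G$, and $u=u^0$ outside $R_0(1/2)$. By Lemma \ref{super} and the comparison principle, $v\le u-u^0$.

Take any scheme as in (ii). The function $\pi\mapsto\sup_\alpha\inf_\beta\sum a_l^{\alpha\beta}\pi_l$ is continuous and nonnegative at each $\pi^\alpha$, hence on $\Pi$. Second differences are exact on $u^0$, so Lemma \ref{sub} gives $H_h[w-u^0]\ge0$. On $\partial_hG$ we have $w=w^0\le u^0+\varepsilon_0/2$. Therefore $v_h\ge w-u^0-\varepsilon_0/2$.

At a grid point nearest to $\frac34e_{y_0}$ we have $u=u^0$ and, owing to the beams, $w\ge u^0+\varepsilon_0$. So $v_h-v\ge\varepsilon_0/2$ there. In view of \eqref{eps}, the theorem is proved.

\section{A general scheme for error estimates}\label{s5}

In this section $N$ depends only on $d$ and $\delta$. For $\eta\ge0$ let $\cK_\eta$ be the set of $u\in C^1(B_1)$ with $u(0)=0$ and $|Du|\le1$ that are viscosity solutions of some equation $F(D^2u,x)=0$, where $F$ is continuous and
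\begin{gather*}
F(M,x)-F(M',x)\le\cM^+(M-M'),\\
|F(M,x)-F(M,x')|\le\eta(1+|M|).
\end{gather*}
We use three standard facts.

(F1) If $u_n\in\cK_{\eta_n}$ and $\eta_n\to0$, then along a subsequence $u_n\to u\in\cK_0$ in $C^1_{\rm loc}(B_1)$, and the operators converge locally uniformly to an operator for $u$. This follows from Caffarelli's $C^{1,\alpha}$ estimate (\cite[Theorem 8.3]{CC} and its proof) and the stability of viscosity solutions.

(F2) If $u\in\cK_0$ and $\ell$ is affine on $\bR^{2d}$, then $w=\ell(x,Du(x))$ satisfies $\cM^-(D^2w)\le0\le\cM^+(D^2w)$. Hence it obeys the Harnack inequality and the interior H\"older estimate (\cite[Chapters 4 and 5]{CC}).

(F3) There is $\mu=\mu(d,\delta)\in(0,1)$ with the following property. Let $w$ satisfy these two inequalities and $|w|\le1$ in $B_1$, and let $T>0$. Then for all $x\in B_{1/2}$ outside a set of measure $NT^{-\mu}$, the function $w$ is within $T|\cdot-x|^2$ of an affine function in $B_1$ (\cite{Li}, \cite[Proposition 3.1]{ASS}).

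For a ball $B$ of radius $R$ and $u\in C^1(B)$ define a seminorm on $\bR^d$ by
$$
\|y\|=R^{-1}\inf_{\ell\text{ affine}}\ \sup_B|D_yu-\ell| .
$$
Its singular values are
$$
\sigma_j(u,B)=\min_{\dim V=d-j+1}\ \max_{y\in V,\,|y|=1}\|y\| .
$$
Set $\Psi_j=(\sigma_1\cdots\sigma_j)^{1/j}$ and $\sigma_{d+1}=\Psi_{d+1}=0$. By John's lemma, the volume of $\{\|y\|\le1\}$ is comparable to $\Psi_d^{-d}$. The functions $\Psi_j(\cdot,B_1)$ are lower semicontinuous in $C^1_{\rm loc}(B_1)$. There is $c_1=c_1(d)\ge1$ such that $|D(u-P)|\le c_1R\,\Psi_1(u,B)$ in $B$ for some quadratic polynomial $P$.

Fix $t\in(0,1/200)$. For a concave Lipschitz function $\Phi$ on $\bR^{2d}$ and $x\in\bar B_{1/4}$ put
$$
g(\Phi,x)=\inf_{\ell\ge\Phi}\ \sup_{x'\in B_{5t}(x)}(\ell-\Phi)(x',Du(x')),
$$
where $\ell$ is affine. An affine majorant of a sum of concave functions is a sum of affine majorants, so $g(\Phi+\Phi',x)\ge g(\Phi,x)$. The function $\Phi_0(x)=\min_{|y|\le1}(|y|^2-2\langle y,x\rangle)$ equals $-|x|^2$ in $B_1$ and has $g(\Phi_0,x)\ge t^2$.

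Let $\Gamma_j(u)$ be the infimum of $\sup_{B_{1/2}}|\Phi(\cdot,Du)|$ over all $\Phi$ such that
$$
g(\Phi,x)\ge t^2\Psi_j(u,B_t(x))\qquad\text{for all }x\in\bar B_{1/4}.
$$
Multiples of $\Phi_0$ show that $\Gamma_j$ is bounded on $\cK_0$. It is also upper semicontinuous in $C^1_{\rm loc}$. Indeed, the slopes of the majorants are bounded by the Lipschitz constant of $\Phi$, and $(1+\varepsilon)\Phi+\varepsilon\Phi_0$ satisfies the constraint with a margin.

\begin{lemma}\label{key}
There is $\kappa_0=\kappa_0(d,\delta)>1/3$ such that, if $u\in\cK_0$ and $\sigma_{j+1}(u,B_1)=0$, then $\Gamma_j(u)\le Nt^{\kappa_0}\Psi_j(u,B_1)$.
\end{lemma}

Proof. The derivatives of $u$ along a subspace of dimension $d-j$ are affine. Hence, up to a quadratic polynomial, $u$ is a function of $j$ variables, and (F2) holds in these variables. So we may assume that $j=d$. We may also assume that $\Psi:=\Psi_d(u,B_1)>0$.

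Choose a basis $y^1,\dots,y^d$ with $\|y^a\|\le1/(2d)$ and with determinant at least $(N\Psi)^{-d}$. Subtracting affine functions from the $D_{y^a}u$, we get a vector function $w$ with $|w|\le1$. It suffices to construct $\Phi$ as a function of $(x,w)$.

Let $\{x_i\}$ be a maximal $t$-separated subset of $\bar B_{1/4}$. Let $A_i^{-d}$ be the volume of the set of $y$ for which $\langle y,w\rangle$ is within $1$ of an affine function in $B_{2t}(x_i)$. Put $T_i=A_i/t^2$. For $x\in B_t(x_i)$ we have
\begin{equation}\label{Ai}
t^2\Psi_d(u,B_t(x))\le N\Psi\,t^3T_i .
\end{equation}
The function $\Phi_1=\Phi_0(w)$ satisfies
\begin{equation}\label{g1}
g(\Phi_1,x)\ge\inf_{w_0}\sup_{B_{2t}(x_i)}|w-w_0|^2\ge t^4T_i^2/N .
\end{equation}

By (F3), the number of $i$ with $T_i>NT$ is at most $Nt^{-d}T^{-\mu}$. Hence the masses $m_i=t^dT_i^{\mu/2}$ have a bounded sum. Let $z_i=(x_i,w(x_i))$. By Aleksandrov's existence theorem and maximum principle (\cite[Theorems 1.6.2 and 1.4.2]{Gu}), the ball of radius $3$ in $\bR^{2d}$ carries a concave function, bounded by $N$, whose superdifferential at each $z_i$ has volume $m_i$. Let $\Phi_2$ be the infimum of its supporting affine functions at the points $z_i$. It is Lipschitz continuous and bounded by $N$ on the graph of $w$.

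Suppose that $\ell\ge\Phi_2$ and that $\ell-\Phi_2\le g$ on the graph over $B_{4t}(x_i)$. Let $\ell'$ support $\Phi_2$ at $z_i$. Then $\ell'-\ell+g$ is nonnegative on this part of the graph and is at most $g$ at $z_i$. By the Harnack inequality, $|\ell'-\ell|\le Ng$ on the graph over $B_{2t}(x_i)$. This confines the $w$-slope of $\ell'$ to a set of volume $(Ng/A_i)^d$. For each $w$-slope, it confines the $x$-slope to a set of diameter $Ng/t$. Hence $m_i\le(Ng^2/(tA_i))^d$. With $\tau=\mu/(4d)$ this means that
\begin{equation}\label{g2}
g(\Phi_2,x)\ge t^2T_i^{1/2+\tau}/N .
\end{equation}

Take the geometric mean of \eqref{g1} and \eqref{g2} with the weights $\theta=(1-2\tau)/(3-2\tau)$ and $1-\theta$. It gives $g(\Phi_1+\Phi_2,x)\ge t^{2+2\theta}T_i/N$. In view of \eqref{Ai}, the assertion holds with $\kappa_0=1-2\theta>1/3$. The lemma is proved.

Fix $\kappa$ with $1/3<\kappa<\min(\kappa_0,1/2)$.

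\begin{lemma}\label{step}
There exist $r\in(0,1/8)$ and $c_2,\dots,c_d\ge1$, depending only on $d$ and $\delta$, such that the following holds with $\Psi=\sum_{j=1}^dc_j\Psi_j$. Let $u\in\cK_0$ and $\Psi(u,B_1)\le1$. Let $\phi:B_{1/2}\to[-\infty,0]$ be upper semicontinuous with $\phi(0)=0$. Then there are $x_1\in B_{1/4}$, $y\in\bR^d$, and a quadratic polynomial $Q$ such that $\phi-D_yu-Q$ has a finite strict maximum over $B_r(x_1)$ at $x_1$, and
$$
\cM^+(D^2Q)\le\tfrac12-r^{-\kappa}\big(\Psi(u,B_r(x_1))+r^{1/2}\big).
$$
\end{lemma}

Proof. Lemma \ref{key}, compactness, and semicontinuity show that for each $e>0$ there is $C_j(e,t)$ such that on $\cK_0$
$$
\Gamma_j\le Nt^{\kappa_0}\Psi_j(\cdot,B_1)+e+C_j(e,t)\Psi_{j+1}(\cdot,B_1).
$$
Define successively $c_{j+1}=1+t^{-\kappa_0}c_jC_j(t^{\kappa_0}/c_j,t)$. Then $\sum c_j\Gamma_j(u)\le Nt^{\kappa_0}$ for our $u$, with $N$ independent of $t$. Add the corresponding concave functions and $t^{\kappa_0}\Phi_0$, and normalize. We obtain $\Phi$ such that $|\Phi(\cdot,Du)|\le1$ in $B_{1/2}$ and
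$$
g(\Phi,x)\ge\bar g(x):=N^{-1}\big(t^{2-\kappa_0}\Psi(u,B_t(x))+t^2\big).
$$

From now on we regard $\Phi$ and affine functions $\ell$ as functions of $x$ by substituting $Du(x)$. If $\ell$ supports $\Phi$ at a point of $\bar B_{1/4}$, then $\ell-\Phi\le N$ in $B_{1/3}$ by the Harnack inequality. In particular $\bar g\le N$.

Let $W=N_2\phi-\Phi-N_1|x|^2$, where $N_2$ is chosen later. Let $p=p(d,\delta)\ge2$ be such that $\cM^-(D^2|x|^{-p})\ge|x|^{-p-2}$. Put
$$
\lambda=\lceil\ln(1/t)\rceil,\qquad s=t/(N_3\lambda),\qquad\theta=(s/6t)^p .
$$
Let $x_0$ maximize $W+\theta\bar g/8$ over $\bar B_{1/4}$. For a suitable $N_1$ we have $|x_0|\le1/8$. Let $\ell$ support $\Phi$ at $x_0$, and put $g_0=\bar g(x_0)$.

The maxima $S_i$ of $\ell-\Phi$ over $\bar B_{5t+it/\lambda}(x_0)$, $0\le i\le\lambda$, lie between $g_0\ge t^2/N$ and $N$. Hence $S_{i+1}\le NS_i$ for some $i$. Let $S_i$ be attained at $x^*$, and let $\ell'$ support $\Phi$ at $x^*$. The function $\ell-\ell'$ is at most $\ell-\Phi\le NS_i$ in $B_{t/\lambda}(x^*)$ and equals $S_i$ at $x^*$. By (F2), for a suitable $N_3$,
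\begin{equation}\label{ball}
\ell-\Phi\ge\ell-\ell'\ge g_0/2\qquad\text{in }\bar B_{2s}(x^*).
\end{equation}

Let $b=\min(1,s^p|x-x^*|^{-p})$, so that $b(x_0)\ge\theta$. Let $x_1$ maximize $W-(\ell-\Phi)+g_0b/4$ over $\bar B_{1/4}$. The two maximality properties give
$$
(\ell-\Phi)(x_1)+\theta\bar g(x_1)/8+\theta g_0/8\le g_0b(x_1)/4 .
$$
Together with \eqref{ball}, this shows that $2s<|x_1-x^*|<12t$ and $\bar g(x_1)\le2g_0/\theta$.

For $r=s/N$ there is a quadratic polynomial $q$ that touches $b$ strictly from below at $x_1$ in $B_r(x_1)$ and has $\cM^-(D^2q)\ge\theta t^{-2}/N$. Define $y$ and $Q$ by
$$
N_2(D_yu+Q)=\ell+N_1|x|^2-g_0q/4,\qquad N_2=8dN_1/\delta .
$$
The required maximum is attained at $x_1$. Since $\Psi(u,B_r(x_1))\le(t/r)\Psi(u,B_t(x_1))$, we get
$$
\cM^+(D^2Q)\le\tfrac14-N^{-1}\theta^2(r/t)\,t^{-\kappa_0}\Psi(u,B_r(x_1)).
$$
Here $\theta$ and $r/t$ are comparable to powers of $\ln(1/t)$, and $\kappa<\min(\kappa_0,1/2)$. It remains to take $t$ small. The lemma is proved.

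\begin{lemma}\label{discrete}
There exist $\eta_1,\eta_2\in(0,1/8)$, depending only on $d$ and $\delta$, with the following properties. Let $Z\subset B_{1/2}$ be a finite set containing $0$, and let $w\le u$ on $Z$ and $w(0)=u(0)$.

(i) Let $u\in\cK_{\eta_1}$, $\Psi(u,B_1)\le1$, and $0<\varepsilon\le\eta_1$. Then there are $x_1\in Z\cap B_{1/4}$, $y\in B_r$, $m\in[r^{1/2},1/\eta_1]$, and a quadratic polynomial $Q$ such that $w-u(\cdot+y)-Q$ attains its maximum over $Z\cap B_{r/2}(x_1)$ at $x_1$, and
$$
\Psi(u,B_r(x_1+y))\le m,\qquad\cM^+(D^2Q)\le\varepsilon(\tfrac12-r^{-\kappa}m).
$$
Moreover, $|y|$, $(u-w)(x_1)$, and the coefficients of $Q$ are bounded by $\varepsilon/\eta_1$.

(ii) Let $u\in\cK_{\eta_2}$, with operator $F$. Then there are $x_1\in Z\cap B_{1/4}$ and a quadratic polynomial $P$ such that $w-P$ attains its maximum over $Z\cap B_{\eta_2}(x_1)$ at $x_1$, and $F(D^2P,0)\le\eta_1/4$. Moreover, $(u-w)(x_1)$ and the coefficients of $P$ are bounded by $1/\eta_2$.
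\end{lemma}

Proof. Suppose that (i) fails for $\eta_1=1/n$ and some $u_n,w_n,\varepsilon_n$, for all large $n$. By (F1) we may assume that $u_n\to u\in\cK_0$. Then $(u_n(\cdot+\varepsilon_ny)-u_n)/\varepsilon_n\to D_yu$ locally uniformly. Extend $w_n$ by $-\infty$, and apply Lemma \ref{step} to the upper relaxed limit $\phi$ of $(w_n-u_n)/\varepsilon_n$. Strict maxima are stable under such limits. So for infinitely many $n$ the conclusion holds at points converging to $x_1$, with $\varepsilon_ny$, $\varepsilon_nQ$, and $m=\Psi(u,B_r(x_1))+r^{1/2}$. This is a contradiction.

Suppose that (ii) fails for $\eta_2=1/n$, for all large $n$. Then the upper relaxed limit $w$ of $w_n$ satisfies $F(D^2w)\ge\eta_1/4$ in $B_{1/4}$ in the viscosity sense, where $F$ is the limit operator. But $F(D^2u)=0$, and $w-u$ has a maximum at $0$. This contradicts the maximum principle for semicontinuous functions \cite{CIL}. The lemma is proved.

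\section{Proof of Theorem \ref{upper}}\label{s6}

Now $N$ may also depend on $\gamma,\delta_1,\Lambda$, and $G$. Assume at first that $c^{\alpha\beta}$ and $f^{\alpha\beta}$ are Lipschitz continuous with constant $NR_0^{-2}$, where $R_0\in(0,1]$. We show that
\begin{equation}\label{lip}
|v_h-v|\le Nh^\kappa R_0^{-1-\kappa}.
\end{equation}

As $G\in C^2$, for any $N'$ there is a barrier $\rho\in C^2(\bar G)$, comparable to $\dist(\cdot,\partial G)$, with $\cM^+(D^2\rho)+N'|D\rho|\le-1$. It yields $|v|+|v_h|\le N\rho$ for small $h$. The interior $C^{1,\alpha}$ estimate \cite{Sw,Kr14b} uses only the bounds on $c$ and $f$, and it then gives $v\in C^1(G)$ and $|Dv|\le N$.

\begin{lemma}\label{local}
There is $N_0$ with the following property. Let $x_0\in G_h$, $B_R(x_0)\subset G$, and $N_0h\le R\le R_0/N_0$. Let $Q$ be a quadratic polynomial such that $v_h-v-Q$ attains its maximum over $G_h\cap B_{R/2}(x_0)$ at $x_0$, and let $v_h(x_0)\ge v(x_0)$. Then
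$$
\cM^+(D^2Q)+N|DQ(x_0)|+NR|D^2Q|\ge-Nh^\kappa R^{-1-\kappa}.
$$
\end{lemma}

Proof. Put $r_k=Rr^k$, and let $k_*$ be the largest integer with $\eta_2r_{k_*}>h\max_\Lambda|l|$. Put $\varepsilon_k=\eta_1r^{\kappa(k_*-k)}$, so that $\varepsilon_0$ is comparable to $(h/R)^\kappa$. For $k\le k_*$ we construct grid points $x_k$, vectors $Y_k$, quadratic polynomials $Q_k$, and numbers $m_k$ such that

(a) $v_h-v(\cdot+Y_k)-Q-Q_k$ attains its maximum over $G_h\cap B_{r_k/2}(x_k)$ at $x_k$;

(b) the balls $B^k=B_{r_k}(x_k+Y_k)$ are nested, $\Psi(v,B^k)\le m_k$, and $m_k\ge r^{1/2}m_{k-1}$ for $k\ge1$.

Start with $Y_0=0$, $Q_0=0$, and $m_0=N/R$. Given step $k$, choose a quadratic polynomial $P_k$ that equals $v$ at $x_k+Y_k$ and satisfies $|D(v-P_k)|\le m_kr_k$ in $B^k$. Comparing consecutive polynomials gives
$$
|D^2P_k|\le N\sum_{i\le k}m_i\le Nr^{-k/2}m_k .
$$
The function $u(x)=m_k^{-1}r_k^{-2}(v-P_k)(x_k+Y_k+r_kx)$ solves the equation obtained by rescaling \eqref{isaacs}, with $v$ and $Dv$ in the lower-order terms regarded as given functions of $x$. Hence $u\in\cK_\eta$ with
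$$
\eta=Nr_k\big(1+(|D^2P_k|+R_0^{-2})/m_k\big)\le NR/R_0 .
$$
For large $N_0$ this is less than $\eta_1$ and $\eta_2$. Let $w$ be the function $v_h-Q-Q_k-P_k(\cdot+Y_k)$, rescaled in the same way about $x_k$ and normalized to vanish at the origin.

If $k<k_*$, then Lemma \ref{discrete} (i) with $\varepsilon=\varepsilon_k$ yields step $k+1$, with $m_{k+1}=m\,m_k$ and $|Y_{k+1}-Y_k|\le N\varepsilon_kr_k$. The difference $Q_{k+1}-Q_k$ is the rescaled polynomial of that lemma plus the affine function $P_k(\cdot+Y_k)-P_k(\cdot+Y_{k+1})$, normalized to vanish at $x_k$. Put $\theta_k=\varepsilon_km_k$ and $\Theta=\sum_{k\le k_*}\theta_k$. Then $\cM^+(D^2Q_{k+1}-D^2Q_k)\le\theta_k/2-\theta_{k+1}$, and so
\begin{equation}\label{gain}
\cM^+(D^2Q_{k_*})\le\theta_0-\Theta/2 .
\end{equation}

For $k=k_*$ apply Lemma \ref{discrete} (ii), and write $\bar x=x_k+Y_k$. We get a grid point $x_*$ and a quadratic polynomial $P_*$, which is $P_k(\cdot+Y_k)$ plus the rescaled polynomial of that lemma. With $\Pi=P_*+Q+Q_k$, the function $v_h-\Pi$ is not larger at the points $x_*\pm hl$, $l\in\Lambda$, than at $x_*$. Write $H[u]=H(D^2u,Du,u,x)$. By the monotonicity of the scheme and by Lemma \ref{discrete} (ii),
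\begin{equation}\label{two}
\begin{gathered}
H(D^2\Pi,D\Pi(x_*),v_h(x_*),x_*)\ge-Nh|D^2\Pi|,\\
H(D^2P_*,Dv(\bar x),v(\bar x),\bar x)\le\theta_{k_*}/4 .
\end{gathered}
\end{equation}

The numbers $\varepsilon_kr_k$ decrease geometrically, and $\varepsilon_0m_k\le\theta_k$. Summing the bounds of Lemma \ref{discrete}, we therefore get
\begin{gather*}
h+|x_*-\bar x|\le N\varepsilon_0R,\qquad\varepsilon_0|D^2P_*|+|D^2Q_{k_*}|\le N\Theta,\qquad\varepsilon_0\le NR\theta_0,\\
|D\Pi(x_*)-Dv(\bar x)|+(v(\bar x)-v_h(x_*))_+\le NR\Theta+N|DQ(x_0)|+NR|D^2Q| .
\end{gather*}
Subtract the inequalities \eqref{two}, and use \eqref{gain} and the Lipschitz continuity of the data. This gives
$$
0\le\cM^+(D^2Q)+N|DQ(x_0)|+NR|D^2Q|+\theta_0-\Theta/4+N(R/R_0)\Theta .
$$
The constants $N$ do not depend on $N_0$, so for large $N_0$ the sum of the last two terms is negative. Since $\theta_0\le Nh^\kappa R^{-1-\kappa}$, the lemma is proved.

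\medskip
Take the barrier $\rho$ with $N'$ equal to the constant $N$ of Lemma \ref{local}, and put $\zeta=\rho^{1-\kappa}$. Since $|D\rho|$ is bounded below near $\partial G$, for some $c_0>0$
$$
\cM^+(D^2\zeta)+N'|D\zeta|\le-2c_0\rho^{-1-\kappa}.
$$
Let $\theta=N_1h^\kappa R_0^{-1-\kappa}$, and suppose that $v_h-v-\theta\zeta$ has a positive maximum over $G_h$ at $x_0$. Put $R=c\min(\rho(x_0),R_0)$. For a small constant $c$, the oscillation of $D^2\zeta$ in $B_R(x_0)$ and the number $R|D^2\zeta(x_0)|$ are small multiples of $\rho^{-1-\kappa}(x_0)$. Hence $\theta\zeta$ is touched from above at $x_0$ in $B_R(x_0)$ by a quadratic polynomial $Q$ for which the left side in Lemma \ref{local} is at most $-c_0\theta\rho^{-1-\kappa}(x_0)$.

For large $N_1$ this contradicts that lemma, unless $R<N_0h$. In that case either $\rho(x_0)\le Nh$, and the maximum is at most $Nh$, or $R_0\le Nh$, and \eqref{lip} is trivial. This proves the upper bound for $v_h-v$ in \eqref{lip}. The order of the supremum and the infimum played no role, so the same argument applies to $-v_h$ and $-v$.

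In the general case, mollify $c^{\alpha\beta}$ and $f^{\alpha\beta}$ on a scale $\varepsilon\in(0,1)$. By the comparison principles and the barrier, this changes $v$ and $v_h$ by at most $N\varepsilon^\gamma$. Estimate \eqref{lip} applies to the new data with $R_0=\varepsilon^{(1-\gamma)/2}$, so
$$
|v_h-v|\le N\varepsilon^\gamma+Nh^\kappa\varepsilon^{-(1-\gamma)(1+\kappa)/2}.
$$
Choosing $\varepsilon$ to balance the two terms, we obtain the exponent
$$
\nu=\frac{2\kappa\gamma}{1+\gamma+\kappa(1-\gamma)},
$$
which exceeds $\gamma/(2+\gamma)$ because $\kappa>1/3$. The theorem is proved.

\end{document}
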